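\documentclass[letterpaper]{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Be}{Beta}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}

\title{The Directed Landscape From Polymers With Signed and Complex Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that Kardar--Parisi--Zhang fluctuations can survive destructive interference. Stochasticizing the star-triangle relation over $\R$ or $\mathbb{C}$ yields a directed polymer whose weights have random signs or random phases. We compute its free energy in every direction and prove that the logarithm of the modulus of its partition function converges, in finite-dimensional distributions, to the directed landscape. In particular, it has GUE Tracy--Widom fluctuations. The proof uses neither monotonicity nor a formula for the law of the partition function. Instead, the Yang-Baxter equation lets us trade the rows of the lattice, one at a time, for a few nearly critical rows, which behave as Brownian last passage percolation.
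\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Stochastic solutions to the Yang-Baxter equation are valued chiefly because their large-scale behavior can be determined. Integrable models account for most of what is known rigorously about the Kardar--Parisi--Zhang (KPZ) universality class. The full scaling limit of that class is the \emph{directed landscape} of Dauvergne--Ortmann--Vir\'ag \cite{DOV}. Convergence to it has been proven for solvable last passage models \cite{DOV,DV}, for the asymmetric simple exclusion process and the stochastic six-vertex model \cite{ACH}, and for the log-gamma polymer \cite{XZ}, among others; see also \cite{DZ}. In \cite{ABB}, Aggarwal--Borodin--Bufetov gave a general procedure, called \emph{stochasticization}, for producing further stochastic integrable systems. It is natural to ask whether systems obtained in this way can reach parts of the KPZ class that the earlier ones do not.

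One such part is governed by interference. Nguyen--Spivak--Shklovskii \cite{NSS} modeled tunneling through a disordered insulator by a sum over directed paths whose weights have random signs; in a magnetic field the weights are complex. Medina--Kardar--Shapir--Wang \cite{MKSW} predicted in 1989 that the logarithm of the modulus of such a sum has the KPZ exponents, while Zhang \cite{YZ} proposed different ones. Somoza--Ortu\~no--Prior \cite{SOP} later observed Tracy--Widom statistics numerically for the conductance of two-dimensional Anderson insulators.

Little of this has been proven. Derrida--Evans--Speer \cite{DES} solved the mean-field version of the problem. Kotowski--Vir\'ag \cite{KV} obtained Tracy--Widom fluctuations for a random Schr\"odinger operator whose Green's function is a sum of positive terms. We know of no earlier planar model with interference for which even the fluctuation exponent has been established, apart from models that reduce to positive ones by a gauge transformation or an identity in law. One obstacle is that cancellation destroys the monotonicity and path ordering on which the usual probabilistic arguments rest.

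Our goal in this paper is to prove the prediction, in its strong form, for a two-parameter family of weights over each of $\R$ and $\mathbb{C}$. We define the model in Section \ref{Model}, state the result in Section \ref{Result}, and describe the method in Section \ref{Method}.

\subsection{A Stochastic Model With Interference}
\label{Model}

Let $\F$ be $\R$ or $\mathbb{C}$, let $d \in \{1, 2\}$ be its real dimension, and let $dx$ be Lebesgue measure on $\F$. Set
\begin{equation*}
\| x \| = |x|^d; \qquad \Gamma_{\F} (s) = \frac{\Gamma (ds/2)}{\Gamma \big( d(1 - s)/2 \big)}; \qquad \psi = (\log \Gamma_{\F})'.
\end{equation*}
Observe that $\psi (s) = \psi (1 - s)$. For $a, b, c > 0$ with $a + b + c = 1$, the classical \emph{star-triangle relation} states that
\begin{equation}
\label{star}
\int_{\F} \| x - x_2 \|^{a - 1} \| x - x_1 \|^{b - 1} \| x - x_3 \|^{c - 1} dx = \frac{\pi^{d/2} \Gamma_{\F} (a) \Gamma_{\F} (b) \Gamma_{\F} (c)}{\| x_1 - x_3 \|^a \| x_2 - x_3 \|^b \| x_1 - x_2 \|^c}.
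\end{equation}
This is the Yang-Baxter equation for Zamolodchikov's fishnet model \cite{Zam}. Its right side has a single term. So, following the principle of \cite{ABB}, we may divide the integrand by it to obtain a probability density for $x$. If the frozen spin $x_3$ is sent to infinity, the result is the law of $B x_1 + (1 - B) x_2$, where $B$ is distributed as follows.

\begin{definition}
\label{modeldefinition}
For $a, b > 0$ with $a + b < 1$, let $\Be (a, b)$ be the probability measure on $\F$ with density
\begin{equation*}
\frac{\| x \|^{a - 1} \| 1 - x \|^{b - 1}}{\pi^{d/2} \Gamma_{\F} (a) \Gamma_{\F} (b) \Gamma_{\F} (1 - a - b)}.
\end{equation*}
Let $(B_v)_{v \in \Z^2}$ be independent with this law. Give weight $B_v$ to the edge entering $v$ from the left, and weight $1 - B_v$ to the edge entering $v$ from below. If $q \in \Z^2$ lies in a higher row than $p \in \Z^2$, the \emph{partition function} $Z(p, q)$ is the sum, over all up-right paths from $p$ to $q$ whose first step is up, of the product of the edge weights.
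\end{definition}

If the weights are restricted to $(0, 1)$, this is the Beta polymer of Barraquand--Corwin \cite{BC}. Here they range over all of $\F$. The two paths around a unit square have a random relative sign or phase, so no gauge transformation makes the weights positive.

\subsection{Convergence to the Directed Landscape}
\label{Result}

For $b < w < 1 - a$, set
\begin{equation*}
\mu (w) = \psi (w) - \psi (w - b); \qquad \nu (w) = \psi (w) - \psi (w + a).
\end{equation*}
Fix a direction $\rho > 0$. By Lemma \ref{constants} below, there is a unique $z \in (b, 1 - a)$ with $\rho \mu'(z) + \nu'(z) = 0$, and the numbers
\begin{equation*}
\sigma^2 = -\mu'(z); \qquad \Delta = \rho \mu''(z) + \nu''(z)
\end{equation*}
are positive. Abbreviate $\mu = \mu (z)$ and $\nu = \nu (z)$, and define
\begin{equation*}
G(p, q) = \log \| Z(p, q) \| - (\mu, \nu) \cdot (q - p); \qquad p_N (x, t) = \bigg( \Big\lfloor \frac{2 \rho N t}{\Delta} + \frac{2 N^{2/3} x}{\sigma^2} \Big\rfloor, \Big\lfloor \frac{2 N t}{\Delta} \Big\rfloor \bigg).
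\end{equation*}
We denote the directed landscape by $\cL$.

\begin{thm}
\label{main}
Fix $\F \in \{ \R, \mathbb{C} \}$, parameters $a, b > 0$ with $a + b < 1$, and $\rho > 0$. As $N$ tends to $\infty$,
\begin{equation*}
N^{-1/3} G \big( p_N (x, s), p_N (y, t) \big) \longrightarrow \cL (x, s; y, t), \qquad s < t,
\end{equation*}
in the sense of finite-dimensional distributions in $(x, s; y, t)$. In particular,
\begin{equation*}
\frac{\log \big\| Z \big( (0, 0), (\lfloor \rho n \rfloor, n) \big) \big\| - (\rho \mu + \nu) n}{(\Delta n / 2)^{1/3}}
\end{equation*}
converges in law to the GUE Tracy--Widom distribution as $n$ tends to $\infty$.
\end{thm}

The theorem concerns the weights of Definition \ref{modeldefinition}; we do not treat general signed weights.

\begin{rem}
On a finite box containing $p$ and $q$, define $(\mathsf{K} f)(v) = f(v) - B_v f(v - e_1) - (1 - B_v) f(v - e_2)$, with $f = 0$ outside the box. Then $Z(p, q) = (1 - B_{p + e_2}) \mathsf{K}^{-1} (q, p + e_2)$. The matrix $\big[ \begin{smallmatrix} 0 & \mathsf{K} \\ \mathsf{K}^* & 0 \end{smallmatrix} \big]$ is a self-adjoint hopping operator on a piece of the hexagonal lattice, with random magnetic flux. Theorem \ref{main} thus describes its zero-energy Green's function. The same correspondence was used without flux in \cite{KV}.
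\end{rem}

\subsection{The Method}
\label{Method}

Each row of the lattice is a random linear operator with a spectral parameter $\alpha$, and these operators commute in law. Any row can therefore be moved next to the initial data, where its effect can be computed. We show that, to the required accuracy, this effect depends on $\alpha$ only through two numbers, the second and third cumulants of the row. Hence many ordinary rows can be traded for fewer rows with $\alpha$ close to $z$. We continue until about $N^{0.07}$ rows remain. At that point the sum over paths is close to its largest term, and the model becomes Brownian last passage percolation.

Several ingredients have precedents for positive weights. The measure-preserving map of Lemma \ref{involution} is known for Beta variables on intervals \cite{BRS,CN}. Invariance under permutations of the rows is studied in \cite{Pet,BEMSS}. Our change of measure is a relative of the identity of Rains \cite{Rains} and Emrah--Janjigian--Sepp\"al\"ainen \cite{EJS}, and the Brownian approximation of thin rectangles is from \cite{BS,BM}. Other comparison and Lindeberg-type arguments in the KPZ class appear in \cite{QS,DZ}. Fishnet integrals over $\mathbb{C}$ were evaluated, for a different purpose, in \cite{DKO}.

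\subsection{Outline}

In Section \ref{Algebra} we establish the two exact properties of the model that we use. In Section \ref{Estimates} we collect estimates on sums of random products. We carry out the replacement of rows in Section \ref{Replacement} and prove Theorem \ref{main} in Section \ref{Proof}.

Throughout, $c$ and $C$ denote positive constants that do not depend on $N$, and $\Lambda = (\log N)^2$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$, and an event holds \emph{with overwhelming probability} if its complement has negligible probability. We write $A \prec A'$ if $|A| \le (\log N)^C A'$ for large $N$. The symbols $o_P$ and $O_P$ refer to bounds in probability.

\section{Stationarity and Commutation}
\label{Algebra}

In this section we show that the rows of the model preserve a family of multiplicative random walks and commute in law.

\subsection{A Measure-Preserving Involution}

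Let $b < w < \alpha < 1$. We denote the law $\Be (1 - w, b)$ by $\mathsf{U}(w)$ and the law $\Be (w, 1 - \alpha)$ by $\mathsf{V}(w, \alpha)$. Their densities depend on $w$ through the factors $\| x \|^{-w}$ and $\| x \|^w$, respectively. Differentiating the normalizing constants shows that the means of $\log \| x \|$ under these laws are
\begin{equation*}
\mu (w) = \psi (w) - \psi (w - b); \qquad \nu_{\alpha} (w) = \psi (w) - \psi (w + 1 - \alpha).
\end{equation*}
The weights $B_v$ have law $\mathsf{U}(1 - a)$, and $\nu = \nu_{1 - a}$.

\begin{lem}
\label{constants}
We have $\mu' < 0$. The function $\rho_{\alpha} = -\nu_{\alpha}' / \mu'$ is a bijection from $(b, \alpha)$ to $(0, \infty)$, and $\Delta_{\alpha} = \rho_{\alpha} \mu'' + \nu_{\alpha}''$ is positive.
\end{lem}

\begin{proof}
We have $-\mu'(w) = \int_{w - b}^w \varphi$ and $\nu_{\alpha}'(w) = \int_w^{w + 1 - \alpha} \varphi$, where
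\begin{equation*}
\varphi (s) = -\psi''(s) = 2 \sum_{k \ge 0} \big( (s + 2k/d)^{-3} + (1 - s + 2k/d)^{-3} \big).
\end{equation*}
This function is strictly log-convex, and it is not integrable at $0$ or at $1$. The logarithmic derivative of $\rho_{\alpha}$ is the $\varphi$-weighted average of $\varphi' / \varphi$ over $(w, w + 1 - \alpha)$ minus that over $(w - b, w)$, so it is positive. This proves the bijectivity. Differentiating $\rho_{\alpha} \mu' + \nu_{\alpha}' = 0$ gives $\Delta_{\alpha} = -\rho_{\alpha}' \mu' > 0$.
\end{proof}

From now on $\nu_{\alpha}$, $\rho_{\alpha}$, and $\Delta_{\alpha}$ are evaluated at $z$ unless an argument is shown. The function $\nu_{\alpha} (w) - (\alpha - w)^{-1}$ is analytic and bounded in a complex neighborhood of $w = z$, uniformly in $z < \alpha \le 1 - a$. So, for $\delta = \alpha - z$,
\begin{equation}
\label{critical}
\nu_{\alpha} = \delta^{-1} + O(1); \qquad \sigma^2 \rho_{\alpha} = \delta^{-2} + O(1); \qquad \Delta_{\alpha} = 2 \delta^{-3} + O(\delta^{-2}).
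\end{equation}

\begin{lem}
\label{involution}
The map $(U, V, B) \mapsto (U', V', B')$ given by
\begin{equation*}
V' = 1 - B + \frac{BV}{U}; \qquad U' = \frac{U V'}{V}; \qquad B' = \frac{U (V - 1)}{V - U}
\end{equation*}
is an involution that preserves $\mathsf{U}(w) \otimes \mathsf{V}(w, \alpha) \otimes \mathsf{U}(\alpha)$.
\end{lem}

\begin{proof}
Set $t = V/U = V'/U'$. Then $V' = 1 + B(t - 1)$ and $V = 1 + B'(t - 1)$. Thus, in the coordinates $(t, V, V')$, the map interchanges $V$ and $V'$. We have $U = V/t$ and $B = (V' - 1)/(t - 1)$, so the Jacobian of this change of variables is $\| V t^{-2} (t - 1)^{-1} \|$. The powers of $\| V \|$ cancel, and the density becomes a function of $t$ times
\begin{equation*}
\| 1 - V \|^{-\alpha} \| t - V \|^{b - 1} \| 1 - V' \|^{-\alpha} \| t - V' \|^{b - 1}.
\end{equation*}
This is symmetric in $V$ and $V'$.
\end{proof}

\subsection{Row Operators}

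A \emph{row with parameter} $\alpha \in (b, 1)$ is the random triangular operator
\begin{equation*}
(T_{\alpha} Y)(i) = \sum_{k \le i} Y(k) (1 - B_k) B_{k + 1} \cdots B_i
\end{equation*}
on functions $Y: \Z \rightarrow \F$, where the $B_i$ are independent with law $\mathsf{U}(\alpha)$. It satisfies the recursion $(T_{\alpha} Y)(i) = B_i (T_{\alpha} Y)(i - 1) + (1 - B_i) Y(i)$. The partition functions $Z(p, q)$ are the matrix entries of products of independent copies of $T_{1 - a}$.

We call $U_i = Y(i) / Y(i - 1)$ the \emph{ratios} of $Y$. Suppose that, far enough to the left, they are independent with law $\mathsf{U}(w)$. Since $\mu$ is decreasing, the law of large numbers shows that any finite product of rows with parameters larger than $w$ can be applied to $Y$, and that all sums converge absolutely.

\begin{lem}
\label{stationary}
Let the ratios of $Y$ be independent with law $\mathsf{U}(w)$, where $w < \alpha$. Set $V_i = (T_{\alpha} Y)(i) / Y(i)$, and let $U_i'$ be the ratios of $T_{\alpha} Y$. The map of Lemma \ref{involution} sends $(U_i, V_{i - 1}, B_i)$ to a triple $(U_i', V_i, B_i')$. For each $i$, the variables $V_i$, $(U_j')_{j \le i}$, and $(B_j')_{j \le i}$ are independent, with laws $\mathsf{V}(w, \alpha)$, $\mathsf{U}(w)$, and $\mathsf{U}(\alpha)$, respectively.
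\end{lem}

\begin{proof}
The recursion for $T_{\alpha} Y$ reads $V_i = 1 - B_i + B_i V_{i - 1} / U_i$, which gives the first statement. If this recursion is started at site $-M$ from an independent variable with law $\mathsf{V}(w, \alpha)$, then the second statement follows from Lemma \ref{involution} by induction. Since $\E \log \| B_i / U_i \| < 0$, the solution started at $-M$ converges almost surely to $V_i$ as $M$ tends to $\infty$.
\end{proof}

The next lemma is the form of the Yang-Baxter equation that we need.

\begin{lem}
\label{commute}
For independent rows, the random matrices $T_{\alpha'} T_{\alpha}$ and $T_{\alpha} T_{\alpha'}$ have the same law.
\end{lem}

\begin{proof}
Assume $\alpha < \alpha'$. It suffices to let the matrices act on functions $Y$ supported on $[1, \infty)$. Denote the weights of $T_{\alpha}$ by $U_i$ and those of $T_{\alpha'}$ by $B_i$. Take an independent $V_0$ with law $\mathsf{V}(\alpha, \alpha')$, and apply the map $(U_i, V_{i - 1}, B_i) \mapsto (U_i', V_i, B_i')$ for $i = 1, 2, \ldots$ in turn. By Lemma \ref{involution}, the $B_i'$ and $U_i'$ are independent, with laws $\mathsf{U}(\alpha')$ and $\mathsf{U}(\alpha)$.

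Set $Y_1 = T_{\alpha} Y$, $Y_2 = T_{\alpha'} Y_1$, and $Y_1'(i) = \big( V_i Y_1 (i) - Y_2 (i) \big) / (V_i - 1)$. Let $t = V_{i - 1} / U_i$. The recursion for $Y_2$ and the identity $V_i - 1 = B_i (t - 1)$ give $Y_1'(i) = \big( t Y_1 (i) - Y_2 (i - 1) \big) / (t - 1)$. Since $B_i' = (V_{i - 1} - 1)/(t - 1)$ and $U_i' = V_i / t$, it follows that
\begin{equation*}
Y_1'(i) = B_i' Y_1'(i - 1) + (1 - B_i') Y(i); \qquad Y_2 (i) = U_i' Y_2 (i - 1) + (1 - U_i') Y_1'(i).
\end{equation*}
So, for every $Y$, the function $Y_2$ is also obtained by applying first the row with weights $B_i'$ and then the row with weights $U_i'$.
\end{proof}

\section{Sums of Random Products}
\label{Estimates}

In this section we bound the cancellation in a sum of random products, state a local limit estimate, and show that the largest terms of such a sum rarely lie near a prescribed point.

\subsection{Bounds on Cancellation}

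\begin{lem}
\label{cancel}
Let $U$ have a Beta law whose parameters lie in a fixed compact subset of the allowed range. Then $\log \| U \|$ has exponential tails, and
\begin{equation*}
\PP \big[ \| A + U A' \| < \gamma \| U A' \| \big] \le C \gamma^c
\end{equation*}
for all $A, A' \in \F$ and $\gamma > 0$. This bound also holds if $U$ has a bounded density with respect to the Haar measure $dx / \| x \|$ of $\F^{\times}$.
\end{lem}

\begin{proof}
The tail bound is read from the density. For small $\gamma$, the event confines $U$ to a set of Haar measure at most $C \gamma$. The density of $U$ with respect to Haar measure is bounded in $L^r$ for some $r > 1$, so H\"older's inequality applies.
\end{proof}

Consider a sum $S = \sum_{i = 0}^n K_i U_1 \cdots U_i$ with $n \le N^C$, where the $U_i$ are as in the lemma, independent of each other and of the $K_i$. The lemma compares each tail of this sum with $S$, and each term is a difference of two tails. Hence, with overwhelming probability,
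\begin{equation}
\label{largest}
\Big| \log \| S \| - \max_i \log \| K_i U_1 \cdots U_i \| \Big| \le 2 \Lambda.
\end{equation}
The same holds if the products are taken along the branches of a rooted tree of bounded degree.

We now apply this to rows with parameters in $[z, 1 - a]$. Write $\nabla Y(i) = Y(i) - Y(i - 1)$. If $Y$ vanishes to the left of $-N^C$, then induction on $i$ gives
\begin{equation*}
\nabla T_{\alpha} Y (i) = (1 - B_i) \big( Y(i) - T_{\alpha} Y (i - 1) \big) = (1 - B_i) \sum_{k \le i} \nabla Y(k) B_k \cdots B_{i - 1}.
\end{equation*}
The variable $1 - B_i$ also has a Beta law. So, if $Y$ is independent of the row, then with overwhelming probability, for all $k \le i \le N^C$,
\begin{equation}
\label{onerow}
\begin{aligned}
\log \| \nabla T_{\alpha} Y(i) \| & \ge \log \| \nabla Y(k) \| + \sum_{k < j \le i} \log \| B_j \| - C \Lambda; \\
\log \| T_{\alpha} Y(i) \| & \ge \log \| \nabla T_{\alpha} Y(i) \| - \Lambda.
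\end{aligned}
\end{equation}
Gradients appear because a constant function solves the recursion whatever the weights are. For this reason we also consider $Z^{\nabla} (p, q) = Z(p, q) - Z(p, q - e_1)$, and we define $G^{\nabla}$ from $Z^{\nabla}$ as $G$ was defined from $Z$. Below, $(Z^*, G^*)$ stands for either $(Z, G)$ or $(Z^{\nabla}, G^{\nabla})$.

\begin{lem}
\label{superadditive}
With overwhelming probability, for all $p, r, q \in [-N^5, N^5]^2$ in strictly increasing rows,
\begin{equation*}
G^* (p, q) \ge G^{\nabla} (p, r) + G^* (r, q) - C \Lambda; \qquad G(p, q) \ge G^{\nabla} (p, q) - \Lambda.
\end{equation*}
Moreover, $G^{\nabla} (p, q) \ge -C \Lambda |q - p|$ whenever $q$ is not to the left of $p$.
\end{lem}

\begin{proof}
The last two bounds follow from \eqref{onerow}. For the first, let $v = r + e_2$. As a function of $1 - B_v$, the quantity $Z^* (p, q)$ is affine, and its linear term is $Z^{\nabla} (p, v) Z^* (r, q) / (1 - B_v)$. By Lemma \ref{cancel}, this term has norm at most $e^{\Lambda} \| Z^* (p, q) \|$. By \eqref{onerow}, $\| Z^{\nabla} (p, v) \| \ge e^{-C \Lambda} \| Z^{\nabla} (p, r) \|$.
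\end{proof}

\subsection{A Local Limit Estimate}

For the rest of the paper we set
\begin{equation*}
\eps = 10^{-4}; \qquad \theta = N^{-1/3}; \qquad \lambda = N^{\eps} \theta; \qquad R = \lfloor \lambda^{-2} \Lambda^{-2} \rfloor.
\end{equation*}

\begin{lem}
\label{smooth}
Let $|w - z| \le \lambda$, and let $s$ be an integer with $N^{\eps} \le s \le \lambda^{-1}$. Let $\Pi$ be a product of $s^2$ independent variables with law $\mathsf{U}(w)$. The density $f$ of $\log \| \Pi \| - s^2 \mu$ satisfies $|f^{(j)} (y)| \le C s^{-j - 1} e^{-|y|/s}$ for $0 \le j \le 3$. Up to a negligible error in total variation, the phase $\Pi / |\Pi|$ is uniform and independent of $\| \Pi \|$.
\end{lem}

\begin{proof}
Under $\mathsf{U}(w)$, the expectation $\E \| U \|^{\ii \xi}$ is proportional to $\Gamma_{\F} (1 - w + \ii \xi) \Gamma_{\F} (w - b - \ii \xi)$, which decays as $|\xi|^{-db}$ by Stirling's formula. Hence its modulus is at most $(1 + \xi^2)^{-c}$, uniformly for $w$ near $z$. The bounds on $f$ follow by Fourier inversion along the lines $\Im \xi = \pm 1/s$.

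Now consider the Fourier transform of $\mathsf{U}(w)$ on the group $\F^{\times}$. On the characters that are nontrivial on phases, its modulus is at most $1 - c$, by the Riemann--Lebesgue lemma. A fixed power of it is integrable, by the Hausdorff--Young inequality. So the density of $\Pi$ differs from its average over phases by at most $C e^{-c s^2}$. Since $\big| \log \| \Pi \| - s^2 \mu \big| \le s^2$ with overwhelming probability, the last claim follows.
\end{proof}

\subsection{Near Maxima}

We will start the model from the following initial data, which approximate a finite collection of narrow wedges.

\begin{definition}
\label{sawtooth}
Fix an odd integer $\kappa$ and a \emph{slope} $\lambda' \in \{ \lambda, \lambda/2 \}$. Let $x_1 < \cdots < x_{\kappa}$ be integers with $|x_k| \le C N^{2/3}$ and $x_{k + 1} - x_k \ge c N^{2/3}$. Let $z_i = z - \lambda'$ for $i \le x_1$, and let $z_i$ switch between $z - \lambda'$ and $z + \lambda'$ immediately after each $x_k$. A \emph{sawtooth} is a function $Y$ with $Y(x_1) = e^{\mu x_1 / d}$ whose ratios $U_i$ are independent with laws $\mathsf{U}(z_i)$. We write $\overline{Y}(i) = \log \| Y(i) \| - \mu i$.
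\end{definition}

Thus $\overline{Y}$ is a random walk with a drift of order $\lambda$ that points upward toward the \emph{peaks} $x_1, x_3, \ldots, x_{\kappa}$. Define the \emph{shift} $(\mathsf{S}_m Y)(i) = e^{-m \mu / d} Y(i + m)$, and let $X$ be an independent uniform element of $\{ 1, \ldots, R \}$.

\begin{lem}
\label{near}
Let $Y$ be a sawtooth, and let $K: \Z \rightarrow \F$ be deterministic, nonzero, and supported in $[-N^3, N^3]$. Set $W(i) = \log \| K(i) (\mathsf{S}_X Y)(i) \|$ and $x = x_k - X$. Uniformly in $K$, $k$, and $t \ge \Lambda^2$,
\begin{align}
\label{near1}
\PP \big[ W(i) \ge \max W - t \text{ for some $i$ with } |i - x| \le t^2 \big] & \prec \lambda^2 t^2; \\
\label{near2}
\PP \Big[ \big| \max_{i \le x} W(i) - \max_{i > x} W(i) \big| \le t \Big] & \prec \lambda t.
\end{align}
\end{lem}

\begin{proof}
Both events depend only on $X$ and the ratios of $\mathsf{S}_X Y$. Change to $\mathsf{U}(z)$ the law of every such ratio within distance $2R$ of one of $x_1, \ldots, x_{\kappa}$. Since $\lambda^2 R \le \Lambda^{-2}$, the likelihood ratio is at most $2$ with overwhelming probability. So we may work with the new law, under which the ratios are independent of $X$. We may also assume that $t$ is an integer and that $t^2 + n \le R$, where $n = \lceil t^2 \Lambda \rceil$, since otherwise the bounds are trivial.

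Let $S$ be a sum of $n$ independent copies of $\log \| U \|$. Cram\'er's moderate deviation theorem gives Gaussian tail asymptotics for $S$ up to $\log N$ standard deviations. Hence, up to a negligible error,
\begin{equation}
\label{cramer}
\PP [\pm S \ge u - t] \le C \, \PP [\pm S > u] \qquad \text{for all } u \in \R.
\end{equation}
Let $M_0$, $M_-$, and $M_+$ be the maxima of $W$ over $|i - x| \le t^2$, over $i \le x - t^2 - n$, and over $i \ge x + t^2 + n$. Condition on $X$ and on all ratios except those in the two gaps of length $n$. Then $M_0 - M_-$ and $M_+ - M_0$ are, up to additive constants, independent copies of $S$. By \eqref{cramer}, the probability in \eqref{near1} is at most $C \, \PP [M_0 > \max (M_-, M_+)]$ plus a negligible term. On the latter event the leftmost maximizer of $W$ is within $t^2 + n$ of $x$. That maximizer is independent of $X$, so this has probability at most $3 (t^2 + n) / R$. This proves \eqref{near1}.

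For \eqref{near2}, let $D$ be the distance from $x$ to the nearer of the two one-sided maximizers. The case $D \le t^2$ is covered by \eqref{near1}. Let $r = 2^j t^2 \le R$. If $D > r$, the event in \eqref{near2} confines the sum of $\log \| U \|$ over the ratios in $(x, x + r]$ to an interval of length $2t$ determined by the other ratios. By the Berry--Esseen theorem, this has conditional probability at most $C t r^{-1/2}$. For the largest $r$ this bound is $\prec \lambda t$.

If also $D \le 2r$, resample the ratios in $(x, x + r]$. With overwhelming probability, the resampled $W$ satisfies the event in \eqref{near1} with $r^{1/2} \Lambda$ in place of $t$. Given the other ratios, it is independent of the original sum. So the case $r < D \le 2r$ has probability $\prec t r^{-1/2} \cdot \lambda^2 r \le \lambda t$, and we sum over $j$.
\end{proof}

\section{Replacing the Rows}
\label{Replacement}

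In this section we find the scaling limit of the model started from a sawtooth. We compute the effect of a single row in Section \ref{OneMove}, and we use it to exchange all of the rows in Section \ref{AllMoves}.

\subsection{The Effect of One Move}
\label{OneMove}

Set $\delta_0 = 1 - a - z$. For $\eta \ge 1 / \delta_0$, a \emph{move of size $\eta$} is one of the following two operators $\mathsf{M}$, each of which comes with a function $\Omega$.
\begin{enumerate}
\item The \emph{row move} $\mathsf{M} = e^{-\nu_{\alpha} / d} T_{\alpha}$, where $\alpha = z + 1/\eta$. Here $\Omega (u) = \int_0^u \big( \nu_{\alpha} (z + v) - \nu_{\alpha} \big) dv$.
\item The \emph{shift move} $\mathsf{M} = \mathsf{S}_m$, where $m = \lceil \eta^2 \rceil$. Here $\Omega (u) = m \int_0^u \big( \mu (z + v) - \mu \big) dv$.
\end{enumerate}
In both cases $\Omega (0) = \Omega'(0) = 0$, and $|\Omega^{(j)} (u)| \le C \eta^j$ for $2 \le j \le 4$ and complex $u$ with $|u| \le c / \eta$.

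\begin{prop}
\label{onemove}
Let $Y$ be a sawtooth, and let $\delta_0 N^{-0.31} \le \delta \le \delta_0$. For $l$ in a fixed finite set, let $\theta_l$ be real with $|\theta_l| \le C \theta$, and let $K_l: \Z \rightarrow \F$ be deterministic, nonzero, and supported in $(-\infty, N^3]$. Assume that the sums in
\begin{equation*}
F(Y) = \prod_l \Big\| \sum_i K_l (i) (\mathsf{S}_X Y)(i) \Big\|^{\ii \theta_l}
\end{equation*}
converge absolutely almost surely. Then there are numbers $A_2$ and $A_3$, bounded by a power of $N$, such that every move of size $\eta \in [\delta^{-1}, N^{\eps} \delta^{-1}]$ satisfies
\begin{equation*}
\E F(\mathsf{M} Y) - \E F(Y) = A_2 \Omega''(0) + A_3 \Omega'''(0) + O (\eta^3 N^{-1 - \eps}).
\end{equation*}
The numbers $A_2, A_3$ do not depend on the move, and the error is uniform in the $K_l$.
\end{prop}

\begin{proof}
Set $\vartheta = \sum_l \theta_l$, $u_k^- = z_{x_k} - z$, $u_k^+ = z_{x_k + 1} - z$, and $\lambda_k = u_k^+ - u_k^-$. We use two scales,
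\begin{equation*}
\ell = \lceil N^{3 \eps} \delta^{-2} \rceil; \qquad s = \lceil N^{10 \eps} \delta^{-1} \rceil.
\end{equation*}
Each of $\eta$, $\ell^{1/2}$, $s$, $\lambda^{-1}$ is smaller than the next by a power of $N$.

\emph{Step 1: A move is a change of measure.} We claim that there are random variables $J_1, \ldots, J_{\kappa}$ such that
\begin{equation}
\label{weight}
\E F(\mathsf{M} Y) = \E \big[ \omega F(Y) \big], \qquad \text{where} \quad \omega = \frac{\exp \big( \ii \vartheta J_1 - \sum_k \lambda_k J_k \big)}{\E \exp \big( -\sum_k \lambda_k J_k \big)}.
\end{equation}
A shift changes the laws of the ratios in the intervals $(x_k - m, x_k]$, and it multiplies the value at $x_1$ by $e^{-m \mu / d}$ times the product of the ratios in the first of them. So \eqref{weight} holds with $J_k = \sum_{x_k - m < i \le x_k} (\log \| U_i \| - \mu)$.

For a row move, adopt the notation of Lemma \ref{stationary}, and set $M = 2N^3$ and $w = z_{x_1}$. If every $z_i$ were equal to $w$, then $V_M$ and the $(U_i', B_i')_{i \le M}$ would be independent. With respect to that law, the true law has density proportional to
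\begin{equation*}
\prod_{i \le M} \| U_i \|^{w - z_i} = \prod_{i \le M} \| U_i' \|^{w - z_i} \cdot \| V_M \|^{z_M - w} \cdot \prod_k \| V_{x_k} \|^{-\lambda_k},
\end{equation*}
since $U_i = U_i' V_{i - 1} / V_i$. The first two factors give $U_i'$ the law $\mathsf{U}(z_i)$ and $V_M$ the law $\mathsf{V}(z_M, \alpha)$. Because the map of Lemma \ref{involution} is an involution, the other $V_i$ are recovered from these variables and the $B_i'$ by running the recursion from right to left. Dropping the primes, we obtain \eqref{weight} with $J_k = \log \| V_{x_k} \| - \nu_{\alpha}$. Here the $B_i$ and $V_M$ are independent of each other and of $Y$, and
\begin{equation}
\label{backward}
V_{i - 1} = 1 - B_i + B_i V_i / U_i.
\end{equation}

The weight $\omega$ does not involve the ratios of $\mathsf{S}_X Y$ to the left of $-N^3$. We condition on those ratios and merge the terms with $i \le -N^3$ into one. So we may assume that each $K_l$ is supported in $[-N^3, N^3]$.

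\emph{Step 2: Exponential test functions.} Define
\begin{equation*}
\xi_k^- = \sum_{x_k - \ell < i \le x_k} \big( \log \| U_i \| - \mu \big); \qquad \xi_k^+ = \sum_{x_k < i \le x_k + \ell} \big( \log \| U_i \| - \mu \big); \qquad \xi_k = \xi_k^- + \xi_k^+.
\end{equation*}
Call the $U_i$ and $B_i$ with $x_k - \ell < i \le x_k + \ell$ the \emph{inner variables} at $x_k$. For a shift, $J_k$ is a function of them, the pair $(\xi_k^- - J_k, \xi_k^+)$ is independent of $J_k$, and
\begin{equation*}
\log \E e^{u J_k} = \Omega (u_k^-) - \Omega (u_k^- - u).
\end{equation*}

For a row, we claim the following up to negligible errors: $J_k$ is a function of the inner variables at $x_k$, the pair $(\xi_k^-, \xi_k^+ + J_k)$ is independent of $J_k$, and
\begin{equation*}
\log \E e^{u J_k} = \Omega (u_k^+ + u) - \Omega (u_k^+) \qquad \text{for } |u| \le C \lambda.
\end{equation*}
To see this, observe that
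\begin{equation}
\label{contract}
\log \E \| B_i / U_i \|^u = \int_{\alpha - u}^{\alpha} \mu (v) dv - \int_{z_i}^{z_i + u} \mu (v) dv \le -c u / \eta \qquad \text{for } 0 \le u \le 1 / (2 \eta).
\end{equation}
Iterating \eqref{backward} expresses $V_{x_k}$ as a sum whose first $\ell$ terms involve only inner variables. Since $\ell \ge N^{\eps} \eta^2$, Markov's inequality and \eqref{contract} show that the rest of the sum has norm at most $e^{-c N^{\eps}}$ with overwhelming probability. By Lemma \ref{cancel}, $\| V_{x_k} \| \ge e^{-\Lambda}$ with overwhelming probability. This proves the first claim.

It also shows that we may compute the joint law of $(J_k, \xi_k^+)$ in the setting of Lemma \ref{stationary}, with $w = z + u_k^+$. There $J_k$ corresponds to $V_0$, which has law $\mathsf{V}(w, \alpha)$; this gives the third claim. The sum $\xi_k^+ + J_k$ corresponds to $V_0 U_1' \cdots U_{\ell}' = V_{\ell} U_1 \cdots U_{\ell}$. By the same truncation, $V_{\ell}$ is a function of $(U_i, B_i)_{1 \le i \le \ell}$ up to a negligible relative error, and these variables are independent of $V_0$. This gives the second claim. By \eqref{contract} and Lemma \ref{cancel}, the exponentials that we consider have fourth moments bounded by a power of $N$, so the exceptional events contribute negligibly to all expectations.

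For both moves we conclude that $|\omega - 1| \prec \lambda \eta$ with overwhelming probability. Next, for complex $\zeta = (\zeta_k)$ with $|\zeta_k| \le \lambda$, set $E_{\zeta} = \exp ( -\ii \vartheta \xi_1^- + \sum_k \zeta_k \xi_k )$. For both moves, the statements above give $\E [\omega E_{\zeta}] = \E [E_{\zeta}] \exp ( \sum_k D_k )$ up to a negligible error, where
\begin{equation*}
D_k = \Omega (u_k^- + \ii \vartheta \mathbf{1}_{k = 1} - \zeta_k) - \Omega (u_k^-) - \Omega (u_k^+ - \zeta_k) + \Omega (u_k^+).
\end{equation*}
Since $\lambda^2 \ell \le 1$, the expectation $\E [E_{\zeta}]$ is bounded. A Taylor expansion of $\Omega$ therefore yields
\begin{equation}
\label{symbol}
\E \big[ (\omega - 1) E_{\zeta} \big] = \Omega''(0) g_2 (\zeta) + \Omega'''(0) g_3 (\zeta) + O (\lambda^4 \eta^4),
\end{equation}
where $g_2$ and $g_3$ are bounded analytic functions that do not depend on the move.

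\emph{Step 3: Removing the dependence on individual inner ratios.} Consider the blocks $I_k = (x_k - \ell, x_k + \ell + s^2]$. Let $\widetilde{Y}$ agree with $Y$ except at the sites of each $I_k$ other than its right endpoint. At those sites, continue from $Y(x_k - \ell)$ using independent copies of the ratios.

With overwhelming probability, $\log \| Y \|$ and $\log \| \widetilde{Y} \|$ differ everywhere by at most $C s \log N$. By \eqref{largest} and its version for trees, $|F(Y) - F(\widetilde{Y})| \prec \theta s$. Moreover, this difference is negligible unless, for some $l$, a term indexed by a block has log-norm within $s \Lambda$ of the largest one. By \eqref{near1}, that has probability $\prec \lambda^2 s^2$. Hence
\begin{equation}
\label{error1}
\E \big| (\omega - 1) \big( F(Y) - F(\widetilde{Y}) \big) \big| \prec \lambda \eta \cdot \theta s \cdot \lambda^2 s^2.
\end{equation}

Let $\Pi_k$ be the product of $e^{-\mu / d} U_i$ over $i \in I_k$. Grouping the terms according to the number of complete blocks to their left, we have
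\begin{equation}
\label{groups}
F(\widetilde{Y}) = e^{-\ii \vartheta \xi_1^-} \prod_l \Big\| \sum_{k = 0}^{\kappa} L_{l, k} \Pi_1 \cdots \Pi_k \Big\|^{\ii \theta_l},
\end{equation}
where the $L_{l, k}$ are independent of the ratios of $Y$ in the blocks. For $v \in \R^{\kappa}$, let $\Psi (v)$ be the average of the product over $l$ in \eqref{groups} when $\log \| \Pi_k \| = v_k$ and the phases of the $\Pi_k$ are independent and uniform. Apply Lemma \ref{smooth} to the last $s^2$ ratios of each block, and let $f_k$ be the resulting densities. Up to a negligible error, the conditional expectation of $F(\widetilde{Y})$ given all inner variables is $e^{-\ii \vartheta \xi_1^-} h(\xi_1, \ldots, \xi_{\kappa})$, where
\begin{equation}
\label{hdefinition}
h(y) = \E \int_{\R^{\kappa}} \Psi (v) \prod_k f_k (v_k - y_k) \, dv.
\end{equation}
The function $h$ does not depend on the move.

\emph{Step 4: Smoothness of $h$.} We claim that every partial derivative of order $j \in \{ 1, 2, 3 \}$ satisfies
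\begin{equation}
\label{derivatives}
|\partial^j h(y)| \prec \theta^j + \theta \lambda s^{2 - j} \qquad \text{for } |y| \le s.
\end{equation}
Define $\Psi_0$ as $\Psi$, but keeping in each sum only a term for which $\| L_{l, k} \|$ is largest. Then $\Psi_0$ is a pure exponential of modulus $1$ with frequencies $O(\theta)$, so it contributes $O(\theta^j)$.

For the contribution of $\Psi - \Psi_0$, let the derivatives fall on the $f_k$. By Lemma \ref{smooth}, it is at most $C s^{-j}$ times the expected average of $|\Psi - \Psi_0|$ against the probability density proportional to $\prod_k e^{-|v_k| / s}$. This average is at most $C \theta s$. Indeed, the $v_k$ have mean size $s$, and by Lemma \ref{cancel} the log-norm of each sum differs from that of its largest term by $O(1)$ on average.

The average is negligible unless, for some $l$, the two largest of the numbers $\log \| L_{l, k} \|$ are within $s \Lambda$ of each other. Apply \eqref{largest} to each group of terms. It shows that, apart from a negligible event, such a tie forces the event in \eqref{near1} or \eqref{near2} with $t = 2 s \Lambda$, for some $l$ and $k$. So it has probability $\prec \lambda s$, and \eqref{derivatives} follows.

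\emph{Step 5: Conclusion.} Let $Q$ be the quadratic Taylor polynomial of $h$ at $0$. With overwhelming probability, $\xi_k \prec \ell^{1/2}$. So, by \eqref{derivatives},
\begin{equation}
\label{error2}
\E \big| (\omega - 1) \big( h(\xi) - Q(\xi) \big) \big| \prec \lambda \eta \cdot \ell^{3/2} \cdot \theta \lambda s^{-1}.
\end{equation}
The expectation $\E [ (\omega - 1) e^{-\ii \vartheta \xi_1^-} Q(\xi) ]$ is obtained by applying $Q(\partial_{\zeta})$ to \eqref{symbol} at $\zeta = 0$. By \eqref{derivatives}, the coefficients of degree $j$ in $Q$ are $\prec \lambda^j$. By Cauchy's estimate, this expectation equals $A_2 \Omega''(0) + A_3 \Omega'''(0)$ up to an error $\prec \lambda^4 \eta^4$, where $A_j = Q(\partial_{\zeta}) g_j (0)$.

It remains to compare \eqref{error1}, \eqref{error2}, and $\lambda^4 \eta^4$ with $\eta^3 / N = \eta^3 \theta^3$. Up to constants and logarithms, the three quotients are
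\begin{equation*}
N^{3 \eps} \theta s^3 \eta^{-2} \le N^{33 \eps - 0.02}; \qquad N^{2 \eps} \ell^{3/2} s^{-1} \eta^{-2} \le N^{-3 \eps}; \qquad N^{3 \eps} \lambda \eta \le N^{5 \eps - 0.02}.
\end{equation*}
Each is smaller than $N^{-\eps}$ by a power of $N$.
\end{proof}

\subsection{From Ordinary to Nearly Critical Rows}
\label{AllMoves}

We need two facts about Brownian last passage percolation. Let $\mathcal{W}_1, \mathcal{W}_2, \ldots$ be independent two-sided standard Brownian motions, and set
\begin{equation*}
\mathcal{B}_n (u, v) = \max_{u = u_0 \le \cdots \le u_n = v} \sum_{j = 1}^n \big( \mathcal{W}_j (u_j) - \mathcal{W}_j (u_{j - 1}) \big).
\end{equation*}
First, by \cite[Theorem 1.3]{DOV} and Brownian scaling,
\begin{equation}
\label{sheet}
n^{-1/3} \big( \mathcal{B}_n (2 x n^{2/3}, n + 2 y n^{2/3}) - 2n - 2 (y - x) n^{2/3} \big) \longrightarrow \cL (x, 0; y, 1)
\end{equation}
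in law, uniformly on compact sets of $(x, y)$. The process $t^{1/3} \cL (x t^{-2/3}, 0; y t^{-2/3}, 1)$ has the law of $\cL (x, 0; y, t)$. Second, $\mathcal{B}_n (0, 1)$ has the law of the largest eigenvalue of an $n \times n$ GUE matrix \cite{Bar}. So \cite[Theorem 1]{LR} gives
\begin{equation}
\label{tail}
\PP \big[ \mathcal{B}_n (0, 1) \ge 2 n^{1/2} + y n^{-1/6} \big] \le C e^{-c y^{3/2}} \qquad \text{for } 0 \le y \le n^{2/3}.
\end{equation}

Now let $\tau = (2t + o(1)) N$, where $t > 0$ is fixed. For $0 \le j \le 3100$, set $\delta_j = \delta_0 N^{-j \eps}$, $\alpha_j = z + \delta_j$, and $m_j = \lceil \delta_j^{-2} \rceil$. Given a sawtooth $Y$, let $Y_j$ be obtained by applying $\mathsf{S}_X$ and independent Poisson numbers of independent row moves and shift moves of size $1 / \delta_j$, with respective means
\begin{equation*}
\frac{\tau}{\Delta_{\alpha_j}} \qquad \text{and} \qquad \frac{\tau \rho_{\alpha_j}}{m_j \Delta_{\alpha_j}}.
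\end{equation*}
By Lemma \ref{commute} and translation invariance, the order of the moves does not affect the law. The rows in $Y_0$ are those of the original model.

\begin{prop}
\label{sawtoothlimit}
Assume that the rescaled peaks $\sigma^2 x_{2r - 1} / (2 N^{2/3})$ converge to points $\mathsf{x}_r$, and that their heights $\theta \overline{Y}(x_{2r - 1})$ converge jointly in law to variables $H_r$. Let $y_l$ be finitely many integers with $\sigma^2 y_l / (2 N^{2/3}) \rightarrow \mathsf{y}_l$. Then, jointly in $l$,
\begin{equation}
\label{limit}
\theta \big( \log \| Y_0 (y_l) \| - \mu y_l \big) \longrightarrow \max_r \big( H_r + \cL (\mathsf{x}_r, 0; \mathsf{y}_l, t) \big)
\end{equation}
in law, where $\cL$ is independent of $H$. The same holds with $\nabla Y_0$ in place of $Y_0$.
\end{prop}

\begin{proof}
We first compare $Y_j$ with $Y_{j + 1}$. For $u \in [0, 1]$, apply the moves of both stages, with the Poisson means of stage $j$ multiplied by $1 - u$ and those of stage $j + 1$ multiplied by $u$. Let $\phi (u)$ be the joint characteristic function of the resulting variables on the left side of \eqref{limit}, at a fixed argument.

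The derivative $\phi'(u)$ is a sum of four terms, one for each kind of move. Each is the derivative of the Poisson mean times the expected change caused by one extra move of that kind. By Lemma \ref{commute}, we may let the extra move act first. Conditioning on the other moves then puts us in the setting of Proposition \ref{onemove} with $\delta = \delta_j$, apart from a negligible event. The $K_l$ are the same for all four terms, and hence so are $A_2$ and $A_3$. At either stage, the sums of $\Omega''(0)$ and of $\Omega'''(0)$ weighted by the Poisson means are
\begin{equation*}
\frac{\tau}{\Delta_{\alpha}} \big( \nu_{\alpha}'(z) + \rho_{\alpha} \mu'(z) \big) = 0; \qquad \frac{\tau}{\Delta_{\alpha}} \big( \nu_{\alpha}''(z) + \rho_{\alpha} \mu''(z) \big) = \tau.
\end{equation*}
So the main terms cancel. By \eqref{critical}, the mean number of moves of size $\eta$ is $O(N \eta^{-3})$, and therefore $\phi'(u) = O(N^{-\eps})$. Thus it suffices to prove the proposition for $Y_{3100}$.

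Write $\delta = \delta_0 N^{-0.31}$ and $\alpha = z + \delta$. Let $n$ be the number of rows in $Y_{3100}$, and let $m$ be the total shift, including $X$. By \eqref{critical} and Chebyshev's inequality, we may condition on values satisfying
\begin{equation}
\label{nm}
n = (t + o(1)) N \delta^3; \qquad \sigma^2 m = n \delta^{-2} + o(N^{2/3}).
\end{equation}
In particular, $n$ is of order $N^{0.07}$. For $q = y_l + m$, we must study $\log \| (T^{(n)} \cdots T^{(1)} Y)(q) \| - n \nu_{\alpha} - \mu q$, and its analog with a gradient. Here the $T^{(j)}$ are independent copies of $T_{\alpha}$, with weights $B_{i, j}$.

With overwhelming probability, for every $k > N$, the paths starting from $-k$ contribute a centered log-norm of at most $-c \delta k + C n k^{1/2} \log k \le -k^{1/2}$. So we may set $Y = 0$ to the left of $-N$. There then remain at most $(3N)^n$ paths. The triangle inequality and \eqref{onerow} show that both quantities under study are within $O(n \Lambda)$ of
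\begin{equation*}
\max_{-N \le k_0 \le \cdots \le k_n = q} \Big( \overline{Y}(k_0) + \sum_{j = 1}^n \sum_{k_{j - 1} < i \le k_j} \big( \log \| B_{i, j} \| - \mu \big) \Big) - n \delta^{-1}.
\end{equation*}
The summands have mean $-\sigma^2 \delta + O(\delta^2)$, variance $\sigma^2 + O(\delta)$, and uniform exponential tails. By the Skorokhod embedding, we can couple the centered partial sums of row $j$ on $[-N, N]$ with $\sigma \mathcal{W}_j$, so that the error is at most $N^{0.255}$ with overwhelming probability. The total error $O(n N^{0.255})$ is $o(N^{1/3})$. So the last display equals
\begin{equation}
\label{brownian}
\max_{-N \le k \le q} \big( \overline{Y}(k) + O(\delta^2 |k|) + \mathcal{G}(k, q) \big) + o(N^{1/3}), \qquad \mathcal{G}(k, q) = \sigma \mathcal{B}_n (k, q) - \sigma^2 \delta (q - k) - n \delta^{-1}.
\end{equation}
Rescale space by $\sigma^2 \delta^2$. Then \eqref{sheet} and \eqref{nm} show that $\theta \mathcal{G}(2 N^{2/3} x / \sigma^2, y_l + m)$ converges in law to $\cL (x, 0; \mathsf{y}_l, t)$, jointly in $l$ and uniformly on compact sets of $x$.

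Since $\sigma^2 \delta (q - k) + n \delta^{-1} \ge 2 \sigma \sqrt{n (q - k)}$, the bound \eqref{tail} gives $\mathcal{G}(k, q) \le C \Lambda (N^{1/3} + |k|^{1/2})$ for all $k$, with overwhelming probability. Cut $\Z$ at $x_2, x_4, \ldots$ into \emph{teeth}, each containing one peak. On each tooth, $\overline{Y}$ at distance $D$ from the peak is at most its value at the peak plus $C \Lambda \lambda^{-1} - c \lambda D$, with overwhelming probability. Therefore the maximum in \eqref{brownian} is attained within $N^{2/3 - \eps / 2}$ of a peak, with probability tending to $1$. Since $\Lambda \lambda^{-1} = o(N^{1/3})$ and $\cL$ is continuous, \eqref{limit} follows.
\end{proof}

\section{Proof of the Main Theorem}
\label{Proof}

In this section we pass from sawtooth initial data to point sources. We treat a single pair of points in Section \ref{OnePoint} and joint laws in Section \ref{Joint}.

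\subsection{A Single Pair of Points}
\label{OnePoint}

For $p = (i, j) \in \Z^2$, let $\mathfrak{x}(p) = i - \rho j$ denote its transversal coordinate. In Proposition \ref{sawtoothlimit}, let $n$ be the number of rows in $Y_0$, and let $m$ be the total shift, including $X$. Place site $k$ of the sawtooth at the lattice point $o_k = (k - m, -n)$, and set $q_l = (y_l, 0)$. The triple $(Y, n, m)$ is independent of the weights $B_v$. With overwhelming probability,
\begin{equation}
\label{position}
n = \tau / \Delta + O(N^{0.6}); \qquad \mathfrak{x}(o_k) = k + O(R).
\end{equation}
We may realize $Y_0 (y_l)$ as $e^{-(n \nu + m \mu) / d} \sum_k Y(k) Z(o_k, q_l)$, and similarly for its gradient. As in the previous proof, the terms with $k < -N^3$ can be discarded. So \eqref{largest} and Proposition \ref{sawtoothlimit} give, jointly in $l$ and in law,
\begin{equation}
\label{maxlimit}
\theta \max_{|k| \le N^3} \big( \overline{Y}(k) + G^* (o_k, q_l) \big) \longrightarrow \max_r \big( H_r + \cL (\mathsf{x}_r, 0; \mathsf{y}_l, t) \big).
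\end{equation}

\begin{prop}
\label{onepoint}
Fix $t > 0$ and $y \in \R$. Suppose that $q$ lies $(2t / \Delta + o(1)) N$ rows above $p$, and that $\mathfrak{x}(q) - \mathfrak{x}(p) = (2y / \sigma^2 + o(1)) N^{2/3}$. Then $\theta G^* (p, q)$ converges in law to $\cL (0, 0; y, t)$.
\end{prop}

\begin{proof}
Translate so that $q$ is the origin. Let $Y$ be a sawtooth of slope $\lambda$ with the single peak $x_1 = \lfloor \mathfrak{x}(p) \rfloor$, and let $\mathcal{J}$ denote the maximum on the left side of \eqref{maxlimit}. For any $\tau = (2t + o(1)) N$, the variable $\theta \mathcal{J}$ converges in law to $\cL (0, 0; y, t)$. Set $N_j = N^{(1 - \eps / 2)^j}$.

We begin with the lower bound. Choose $\tau$ so that the mean row of the sawtooth is $2 N_1 / \Delta$ rows above $p$. We claim that, with probability tending to $1$, the maximizer $k_*$ satisfies $|k_* - x_1| \le N^{2/3 - \eps / 2}$. Indeed, let $Y'$ be an independent sawtooth with the same peak and slope $\lambda / 2$. With overwhelming probability, $\overline{Y'}(k) - \overline{Y}(k) \ge c N^{1/3 + \eps / 2}$ for all $k$ outside this range. On the other hand, by \eqref{maxlimit}, the maxima for $Y$ and for $Y'$ are both $O_P (N^{1/3})$. This proves the claim.

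Since $\max \overline{Y} \le C \Lambda \lambda^{-1}$ with overwhelming probability, the point $r_1 = o_{k_*}$ satisfies
\begin{equation*}
G^* (r_1, q) \ge \mathcal{J} - o_P (N^{1/3}).
\end{equation*}
By \eqref{position}, $r_1$ lies $(2 / \Delta + o_P (1)) N_1$ rows above $p$, and $\mathfrak{x}(r_1) - \mathfrak{x}(p) = o_P (N_1^{2/3})$. The choice of $r_1$ used only weights in the rows strictly above it. So we may condition on $r_1$ and repeat the argument for $G^{\nabla}$, at scale $N_1$ and with $r_1$ in place of $q$. Continuing in this way gives points $r_2, r_3, \ldots$ with $G^{\nabla} (r_{j + 1}, r_j) \ge -O_P (N_j^{1/3})$.

We stop at the first $j$ with $N_j \le N^{0.1}$, which does not depend on $N$. The last bound of Lemma \ref{superadditive} gives $G^{\nabla} (p, r_j) \ge -o_P (N^{1/3})$, and its first bound then yields
\begin{equation}
\label{lower}
G^* (p, q) \ge \mathcal{J} - o_P (N^{1/3}).
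\end{equation}

For the upper bound, choose $\tau$ so that the mean row of the sawtooth is $2 N_1 / \Delta$ rows below $p$, and denote the maximum by $\mathcal{J}'$. Let $o = o_{x_1}$ be the position of the peak. It is independent of the weights, and $\mathfrak{x}(o) - \mathfrak{x}(p) = o_P (N_1^{2/3})$ by \eqref{position}. So \eqref{lower}, applied at scale $N_1$, gives $G^{\nabla} (o, p) \ge -O_P (N_1^{1/3})$. By Lemma \ref{superadditive},
\begin{equation}
\label{upper}
\mathcal{J}' \ge G^* (o, q) \ge G^* (p, q) - o_P (N^{1/3}).
\end{equation}
The proposition follows from \eqref{lower} and \eqref{upper}.
\end{proof}

If two sequences of random variables have the same limit in law and are ordered up to $o_P (1)$, then their difference is $o_P (1)$. Hence the three terms in \eqref{upper} differ from each other by $o_P (N^{1/3})$. For the same reason, Lemma \ref{superadditive} gives
\begin{equation}
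\label{same}
G^{\nabla} (p, q) = G(p, q) + o_P (N^{1/3}).
\end{equation}

\subsection{Joint Laws}
\label{Joint}

We use the following characterization of Dauvergne--Zhang. Let $\mathcal{Q}$ be a countable subfield of $\R$. Let $\mathrm{NW}$ be the set of functions $f: \R \rightarrow \mathcal{Q} \cup \{ -\infty \}$ that are finite exactly on a nonempty finite subset of $\mathcal{Q}$. For $s < t$, set $\cL_{s, t} f(y) = \max_x \big( f(x) + \cL (x, s; y, t) \big)$, and let $\cL_{s, s} f = f$.

\begin{prop}[{\cite[Theorem 1.3 and Remark 1.4]{DZ}}]
\label{characterization}
For $s \le t$ in $\mathcal{Q}$, let $\mathcal{K}_{s, t}$ be random maps from $\mathrm{NW}$ to upper semicontinuous functions. Assume the following.
\begin{enumerate}
\item For each $f$, the function $\mathcal{K}_{s, t} f$ has the law of $\cL_{s, t} f$.
\item The maps associated with disjoint time intervals are independent.
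\item If $s \le r < t$ and $f, g \in \mathrm{NW}$ satisfy $g \le \mathcal{K}_{s, r} f$, then $\mathcal{K}_{r, t} g \le \mathcal{K}_{s, t} f$.
\item For each $f$ and each $h \in \mathcal{Q}$, we have $\mathcal{K}_{s, t} (f + h) = \mathcal{K}_{s, t} f + h$.
\end{enumerate}
Then there is a directed landscape such that, almost surely, $\mathcal{K}_{s, t} f = \cL_{s, t} f$ for all $s < t$ in $\mathcal{Q}$ and $f \in \mathrm{NW}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The Tracy--Widom limit is the case $(y, t) = (0, 1)$ of Proposition \ref{onepoint}. For the joint convergence, choose $\mathcal{Q}$ to contain the coordinates of the points under consideration. By Proposition \ref{onepoint}, the countable family $\theta G \big( p_N (x, s), p_N (y, t) \big)$, indexed by $x, y$ and $s < t$ in $\mathcal{Q}$, is tight. Let $\mathcal{M}$ be a subsequential limit.

The increments of $\mathcal{M}$ over time intervals with disjoint interiors are independent, since they come from disjoint sets of rows. By Lemma \ref{superadditive} and \eqref{same}, almost surely
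\begin{equation}
\label{triangle}
\mathcal{M}(x, s; y, t) \ge \mathcal{M}(x, s; u, r) + \mathcal{M}(u, r; y, t).
\end{equation}

Fix $s < t$, points $\mathsf{x}_1 < \cdots < \mathsf{x}_e$, and finitely many points $\mathsf{y}_l$, all in $\mathcal{Q}$. Translate the lattice so that $p_N (0, t)$ is the origin. Take a sawtooth with peaks at $\lfloor 2 N^{2/3} \mathsf{x}_r / \sigma^2 \rfloor$, whose mean row is $2 N_1 / \Delta$ rows below the points $p_N (\mathsf{x}_r, s)$. The difference $\overline{Y}(x_{2r + 1}) - \overline{Y}(x_{2r - 1})$ has mean
\begin{equation*}
\sigma^2 \lambda (x_{2r - 1} + x_{2r + 1} - 2 x_{2r}) + O(\lambda^2 N^{2/3}).
\end{equation*}
So, by moving each $x_{2r}$ slightly away from the midpoint of the adjacent peaks, we can arrange that $H_1 = 0$ and that the $H_{r + 1} - H_r$ are independent Gaussians with any prescribed means. Their variances are $2 (\mathsf{x}_{r + 1} - \mathsf{x}_r)$.

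On the $r$-th tooth, $\overline{Y} - \overline{Y}(x_{2r - 1})$ is the restriction of the centered profile of a sawtooth with one peak. Hence, for the target $p_N (\mathsf{y}_l, t)$, the maximum over this tooth, minus $\overline{Y}(x_{2r - 1})$, lies between the first two terms of \eqref{upper}. It therefore equals $G \big( p_N (\mathsf{x}_r, s), p_N (\mathsf{y}_l, t) \big) + o_P (N^{1/3})$. By \eqref{maxlimit}, the vectors
\begin{equation*}
\Big( \max_r \big( H_r + \mathcal{M}(\mathsf{x}_r, s; \mathsf{y}_l, t) \big) \Big)_l \qquad \text{and} \qquad \Big( \max_r \big( H_r + \cL (\mathsf{x}_r, s; \mathsf{y}_l, t) \big) \Big)_l
\end{equation*}
have the same law, where $H$ is independent of $\mathcal{M}$ and of $\cL$.

Test these vectors against a bounded continuous function, conditionally on $(H_2, \ldots, H_e)$. This gives two bounded continuous functions on $\R^{e - 1}$ with the same convolution against a nondegenerate Gaussian density. Since the Fourier transform of that density has no zeros, the two functions coincide. Thus the equality in law holds for every deterministic $H$ with $H_1 = 0$, and then for every deterministic $H$.

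For $f \in \mathrm{NW}$ and $y \in \mathcal{Q}$, define $\mathcal{K}_{s, t} f(y) = \max_x \big( f(x) + \mathcal{M}(x, s; y, t) \big)$. We have shown that it has the finite-dimensional distributions of $\cL_{s, t} f$. So it extends to a continuous function on $\R$ with the law of $\cL_{s, t} f$. Let $\mathcal{K}_{s, s}$ be the identity. The first, second, and fourth conditions of Proposition \ref{characterization} now hold, and the third follows from \eqref{triangle}. Applying that proposition and taking $f$ to be finite at a single point, we find that $\mathcal{M}$ has the law of $\cL$ restricted to $\mathcal{Q}$. Since the subsequential limit was arbitrary, the theorem follows.
\end{proof}

\end{document}
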